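\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{remk}[thm]{Remark}
\newtheorem{example}[thm]{Example}

\def\C{\mathbf{C}}
\def\P{\mathbf{P}}
\def\Q{\mathbf{Q}}
\def\R{\mathbf{R}}
\def\Z{\mathbf{Z}}
\def\D{\mathcal{D}}
\def\E{\mathcal{E}}
\def\F{\mathcal{F}}
\def\L{\mathcal{L}}
\def\M{\mathcal{M}}
\def\O{\mathcal{O}}
\def\V{\mathcal{V}}
\def\<{\langle}
\def\>{\rangle}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\alb}{alb}

\begin{document}

\title[Varieties with no nontrivial vector bundles]{Complete toric fourfolds and normal threefolds with no nontrivial vector bundles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We give a condition on a complete fan under which every vector bundle with numerically trivial second Chern character on the associated toric variety is trivial. We use it to construct a complete toric fourfold, with eleven invariant prime divisors, that has no nontrivial vector bundles of any rank, equivariant or not. There are similar examples in all higher dimensions, and there are none in lower dimensions. The same method gives a complete normal complex threefold with no nontrivial vector bundles, and hence a negative answer to Totaro's question on the resolution property for normal threefolds.
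\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

A variety is said to have the resolution property if each of its coherent sheaves receives a surjection from a vector bundle. Totaro asked whether all varieties have this property \cite{Totaro}. Quasiprojective varieties and $\Q$-factorial varieties have it, and so do all surfaces, by theorems of Schr\"oer and Vezzosi in the normal case \cite{SV} and of Gross in general \cite{Gross}. A complete variety of positive dimension with the resolution property must carry a nontrivial vector bundle, because the ideal sheaf of a point has no nonzero global sections.

Payne tested Totaro's question on singular toric varieties, and found complete toric threefolds on which all toric vector bundles of rank at most three are trivial \cite[Theorem~1.1]{Payne}. Here a toric vector bundle is one that is equivariant for the dense torus $T$, and it is called trivial if its underlying bundle is. Our main result removes both the bound on the rank and the equivariance, in every dimension where this is possible. The ground field is arbitrary.

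\begin{thm}\label{main}
For every $n\geq 4$, there is a complete toric variety of dimension $n$ on which every vector bundle is trivial. In particular, it does not have the resolution property.
\end{thm}

\noindent The bound on $n$ is sharp. Complete toric curves and surfaces are projective, and Perling and Schr\"oer proved that every complete toric threefold over an infinite field has bundles of rank three with $c_3$ arbitrarily large \cite{PS}. They tentatively conjectured that every complete $n$-dimensional scheme has bundles of rank $n$ with $c_n$ arbitrarily large, and Theorem~\ref{main} disproves this. Our fan in dimension four has eleven rays and nine maximal cones, and can be checked by hand.

In dimension three, one must therefore either leave the class of toric varieties or keep the equivariance. We treat both cases.

\begin{thm}\label{normal}
There is a complete normal threefold over $\C$ on which every vector bundle is trivial.
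\end{thm}

\begin{thm}\label{equivariant}
There is a complete toric threefold on which every toric vector bundle, of any rank, is trivial.
\end{thm}

\noindent Thus three is the smallest dimension in which the resolution property fails for normal varieties. The threefold in Theorem~\ref{normal} is singular along two curves, and we do not know whether there is an example with isolated singularities. The threefold in Theorem~\ref{equivariant} is not Payne's, and we do not decide whether his example has nontrivial toric vector bundles of higher rank.

\vspace{5pt}

Payne's proof has two parts: a computer search showing that the equivariant Chern class is trivial in low rank, and a classification of the low rank bundles with trivial equivariant Chern class. Cristancho has extended the second part to bundles whose Chern roots are affinely independent, which forces the rank to be at most $n+1$ \cite{Cristancho}. The first part cannot be extended to all ranks, since Gharib and Karu showed that every complete fan has a branched cover with a nontrivial piecewise-linear function \cite{GK}. We use only the Chern classes of degrees one and two, and proceed in the following two steps.
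\begin{enumerate}
\item Find a condition on $X$ under which $\ch_2(\E)\equiv 0$ forces the pullback of $\E$ to a projective resolution to be semistable.
\item Construct varieties satisfying this condition on which $\ch_2(\E)\equiv 0$ for every $\E$.
\end{enumerate}
The first step combines Bogomolov's inequality with the observation that a saturated subsheaf of the pullback has nonpositive degree on contracted curves that sweep out a divisor. Neither ingredient depends on the rank. For the second step, we construct a toric fourfold in which every surface is torsion in the Chow group, a toric threefold on whose fan every piecewise-quadratic function is polynomial, and a normal threefold on which $c_2$ is obstructed by the Albanese map of an exceptional divisor.

The following example shows the effect of our condition on line bundles. As in \cite{Payne}, the piecewise-linear function of a $T$-Cartier divisor $\sum d_\rho D_\rho$ takes the value $d_\rho$ at the primitive generator $v_\rho$, so nef divisors correspond to convex functions.

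\begin{example}[Three long cones]
Let $\Delta$ be a complete fan in $\R^3$ such that, for each $i\in\Z/3$, some cone contains both $-e_i$ and $v_i=3e_i+e_{i+1}$. Let $\Psi$ be convex and linear on each cone, and set $d_i=\Psi(e_i)+\Psi(-e_i)\geq 0$. Then
\[
\Psi(e_{i+1})=\Psi(v_i)+3\Psi(-e_i) \quad\mbox{and}\quad 3\Psi(e_i)\leq \Psi(v_i)+\Psi(-e_{i+1}),
\]
so $d_{i+1}\geq 3d_i$ for all $i$. Hence every $d_i$ vanishes, $\Psi$ is linear, and $X(\Delta)$ has no nontrivial nef line bundles. Theorem~\ref{criterion} shows that the same three cones exclude all nontrivial vector bundles with $\ch_2\equiv 0$.
\end{example}

A bundle $\E$ on a complete variety $X$ is trivial exactly when $H^0(X,\E)\otimes\O_X\to\E$ is an isomorphism. This can be tested after a field extension, so from now on the ground field is algebraically closed. We write $\equiv$ for numerical equivalence.

\section{Semistability and the positive cone}

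Let $Y$ be a smooth projective variety of dimension $n\geq 2$, and let $D_1,\ldots,D_{n-1}$ be nef and big divisors. Semistability for $(D_1,\ldots,D_{n-1})$ refers to the slope $c_1(\F)D_1\cdots D_{n-1}/\operatorname{rk}\F$ of torsion-free sheaves. In positive characteristic, a Frobenius pullback of $\F$ is its pullback under a nonnegative power of the absolute Frobenius. In characteristic zero, the only Frobenius pullback of $\F$ is $\F$ itself. A sheaf is strongly semistable if all of its Frobenius pullbacks are semistable.

\subsection{Results on semistable sheaves}

We use Langer's form of Bogomolov's inequality, which allows nef polarizations and any characteristic.

\begin{thm}[{\cite[Theorems~2.7 and 3.2]{Langer04}}]\label{bogomolov}
Let $\F$ be a torsion-free sheaf of rank $r$ on $Y$.
\begin{enumerate}
\item For some Frobenius pullback of $\F$, all quotients of the Harder--Narasimhan filtration are strongly semistable.
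\item If $\F$ is strongly semistable, then $\bigl(c_1(\F)^2-2r\ch_2(\F)\bigr)D_2\cdots D_{n-1}\geq 0$.
\end{enumerate}
\end{thm}

The case of equality is also well understood.

\begin{thm}\label{flat}
Let $L$ be ample, and let $\V$ be a vector bundle on $Y$ that is strongly semistable for $(L,\ldots,L)$, with $c_1(\V)\equiv 0$ and $\ch_2(\V)\equiv 0$.
\begin{enumerate}
\item Over $\C$, the bundle $\V$ is an iterated extension of unitary flat bundles.
\item In any characteristic, if $Y$ is rational then $\V$ is trivial.
\end{enumerate}
\end{thm}

\noindent Part (1) is due to Simpson \cite[Theorem~2 and Corollary~3.10]{Simpson}. It implies (2) in characteristic zero, by the Lefschetz principle, since a smooth projective rational variety is simply connected and has $H^1(\O)=0$. In positive characteristic, $\V$ and its dual are nef by \cite[Theorem~4.1 and Section~5]{Langer11}, so $\V$ is trivial on every rational curve. Such a bundle on a smooth projective separably rationally connected variety is trivial \cite[Theorem~1.1]{BdS}.

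\subsection{A test for semistability}

For real divisor classes $x$ and $y$, set
\[
(x,y)=x\cdot y\cdot D_2\cdots D_{n-1}.
\]
Then $(D_1,D_1)>0$ and, by the Hodge index theorem, $(x,x)\leq 0$ whenever $(x,D_1)=0$. The next proposition is a variant of Bogomolov's instability theorem and of the usual arguments for changing polarizations; compare \cite[Section~7.3]{HL} and \cite[Section~3]{Langer04}. It is important for us that $B$ need not be nef.

\begin{prop}\label{test}
Let $\V$ be a vector bundle on $Y$ with $c_1(\V)\equiv 0$ and $\ch_2(\V)\equiv 0$. Suppose there is a real divisor class $B$ with $(B,B)>0$ and $(B,D_1)>0$ such that
\[
(B,c_1(\F))\leq 0
\]
for every saturated subsheaf $\F$ of every Frobenius pullback of $\V$. Then $\V$ is strongly semistable for $(D_1,\ldots,D_{n-1})$.
\end{prop}

\begin{proof}
Replacing $\V$ by a Frobenius pullback, we may assume that its Harder--Narasimhan filtration $0=\V_0\subset\cdots\subset\V_\ell=\V$ has strongly semistable quotients. We must show that $\ell=1$. Say $\V_i/\V_{i-1}$ has rank $r_i$ and first Chern class $r_ix_i$, and set $t_i=(x_i,D_1)/(B,D_1)$, so $t_1>\cdots>t_\ell$. Since $x_i-t_iB$ is orthogonal to $D_1$,
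\[
(x_i,x_i)\leq 2t_i(B,x_i)-t_i^2(B,B).
\]
By Theorem~\ref{bogomolov} and the additivity of $\ch_2$,
\[
0\leq \sum r_i(x_i,x_i)\leq 2\sum t_i\,(B,r_ix_i)-(B,B)\sum r_it_i^2 .
\]
Summing by parts, and using $c_1(\V)\equiv 0$, we find
\[
\sum t_i\,(B,r_ix_i)=\sum_{i<\ell}(t_i-t_{i+1})\,(B,c_1(\V_i))\leq 0 .
\]
Therefore every $t_i$ is zero, and $\ell=1$.
\end{proof}

\begin{remk}\label{double}
We will apply this to $\V=\pi^*(\E\oplus\E^\vee)$, where $\pi:Y\to X$ is a resolution of a complete normal variety and $\E$ is a bundle on $X$. Then $c_1(\V)=0$ and $\ch_2(\V)=2\ch_2(\pi^*\E)$, and every Frobenius pullback of $\V$ is pulled back from $X$. If $\V$ is trivial, then so is $\pi_*\V=\E\oplus\E^\vee$. In that case $\E$ is the image of a constant idempotent matrix, and hence is trivial.
\end{remk}

\section{From fans to trivial vector bundles}

Let $X=X(\Delta)$ be a complete toric variety, where $\Delta$ is a fan in $\R^n$ and the lattice is $N=\Z^n$. Bundles and subsheaves in this section are not assumed to be equivariant.

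\subsection{Concavity of first Chern classes}

Let $\pi:Y\to X$ be a toric resolution.

\begin{lem}\label{concave}
Let $\E$ be a vector bundle on $X$, and let $\F\subset\pi^*\E$ be a saturated subsheaf. Choose an invariant divisor $D=\sum d_\rho D_\rho$ with $\det\F\cong\O(D)$. Then, for each $\sigma\in\Delta$, there is a finite set $W$ of linear functions such that
\[
d_\rho=\min_{u\in W}u(v_\rho)
\]
for every ray $\rho$ of the fan of $Y$ that is contained in $\sigma$.
\end{lem}

\begin{proof}
Let $r$ be the rank of $\F$. Since $\F$ is a subbundle away from codimension two, the induced map $\O(D)\to\pi^*\bigwedge^r\E$ does not vanish along any divisor. The image $\phi$ of the rational section $1$ is therefore regular on $T$, and has order exactly $d_\rho$ along $D_\rho$. On the affine variety $U_\sigma$, we may write $\bigwedge^r\E$ as a direct summand of a trivial bundle, so $\phi$ becomes a vector of Laurent polynomials. Let $W$ be the set of exponents that occur in its entries. For $\rho\subset\sigma$, the order of $\phi$ along $D_\rho$ is the least order of an entry, which is $\min_{u\in W}u(v_\rho)$.
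\end{proof}

\subsection{Fans with long cones}

\begin{thm}\label{criterion}
Let $m_1,\ldots,m_n$ be positive integers with
\[
\frac1{m_1}+\cdots+\frac1{m_n}<\frac n{n-1},
\]
and choose indices $j(i)\neq i$ so that the $n$ sets $\{i,j(i)\}$ are distinct. Suppose that, for each $i$, some cone of $\Delta$ contains both
\[
-e_i\quad\mbox{and}\quad v_i=m_ie_i+e_{j(i)}.
\]
If $\E$ is a vector bundle on $X$ and $\ch_2(\E)$ has degree zero on every surface in $X$, then $\E$ is trivial.
\end{thm}

\begin{proof}
Let $z_1,\ldots,z_n$ be the coordinates on $\R^n$. Choose a smooth projective toric variety $Y$ whose fan refines $\Delta$, such that the functions $\max\{0,z_i\}$ and
\[
g_i=\max\bigl\{0,\ \min\{z_i/m_i,\ z_{j(i)}\}\bigr\}
\]
are linear on each of its cones. The vectors $\pm e_i$ and $v_i$ are then primitive generators of rays of this fan. Let $G_i$ be the $\Q$-divisor given by $g_i$, and let $H$ be the divisor given by $\sum\max\{0,z_i\}$. Thus $H$ is the pullback of $\O(1,\ldots,1)$ under a birational morphism $Y\to(\P^1)^n$, so it is nef and big. Let $\V=\pi^*(\E\oplus\E^\vee)$. By the projection formula, $\ch_2(\V)\equiv 0$, and by Remark~\ref{double} it suffices to show that $\V$ is trivial.

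\emph{Step 1.} We show that $\V$ is strongly semistable for $(H,\ldots,H)$. Let $S_{ij}\subset Y$ be the fiber over the identity of the map to $(\P^1)^{n-2}$ that omits the factors $i$ and $j$. It is the toric surface given by the cones in the plane spanned by $e_i$ and $e_j$, and $H^{n-2}=(n-2)!\sum_{i<j}S_{ij}$. After rescaling by a positive constant, the pairing in Proposition~\ref{test} is
\[
(x,y)=\sum_{i<j}x\cdot y\cdot S_{ij}.
\]
Let $D$ be an invariant $\Q$-divisor, with piecewise-linear function $\Psi$. The degree of $D$ on the closure of the $i$th coordinate subgroup is $\Psi(e_i)+\Psi(-e_i)$, so
\begin{equation}\label{HD}
(H,D)=(n-1)\sum_i\bigl(\Psi(e_i)+\Psi(-e_i)\bigr).
\end{equation}
Fix $i$, and write $j=j(i)$. The function $g_i$ vanishes on all coordinate planes except the one spanned by $e_i$ and $e_j$. On the corresponding surface, $G_i$ is pulled back from the weighted blowup of $\P^1\times\P^1$ given by the ray through $v_i$, where it is the exceptional curve. This curve has self-intersection $-1/m_i$, and its intersection numbers with the divisors of $e_i$ and $e_j$ are $1$ and $1/m_i$. By the projection formula,
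\begin{equation}\label{GD}
(G_i,D)=\Psi(e_i)+\frac{\Psi(e_{j(i)})-\Psi(v_i)}{m_i}.
\end{equation}
In particular, $(H,H)=n(n-1)$ and $(G_i,G_i)=-1/m_i$. Since the sets $\{i,j(i)\}$ are distinct, the classes $H,G_1,\ldots,G_n$ are pairwise orthogonal. Now set
\[
B=\frac{1}{n-1}H-G_1-\cdots-G_n.
\]
Then $(B,H)=n$ and $(B,B)=\frac n{n-1}-\sum\frac1{m_i}>0$. By (\ref{HD}) and (\ref{GD}),
\[
(B,D)=\sum_i\frac{\Psi(v_i)+m_i\Psi(-e_i)-\Psi(e_{j(i)})}{m_i}.
\]
Suppose $\O(D)$ is the determinant of a saturated subsheaf of a Frobenius pullback of $\V$. The three vectors $v_i$, $-e_i$, and $e_{j(i)}=v_i+m_i(-e_i)$ lie in one cone of $\Delta$. By Lemma~\ref{concave}, $\Psi$ agrees on them with a minimum of linear functions, so each term of the last sum is nonpositive. Proposition~\ref{test} now gives the claim.

\emph{Step 2.} Let $L$ be ample on $Y$. Suppose $\V$ is strongly semistable for $(H,D_2,\ldots,D_{n-1})$, where each $D_i$ is $H$ or $L$. Proposition~\ref{test}, with $B=H$ and $D_1=L$, shows that $\V$ is strongly semistable for $(L,D_2,\ldots,D_{n-1})$. Slopes do not depend on the order of the divisors, so we may replace the copies of $H$ by $L$ one at a time. Hence $\V$ is strongly semistable for $(L,\ldots,L)$, and it is trivial by Theorem~\ref{flat}.
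\end{proof}

\section{Complete toric varieties with only trivial bundles}

\subsection{Recognizing complete fans}

We verify our examples with the following standard criterion.

\begin{lem}\label{fan}
Consider a finite set of strongly convex $n$-dimensional rational polyhedral cones in $\R^n$. Suppose that every facet of one of the cones is a facet of exactly one other, which lies on the opposite side of it, and that some point lies in exactly one of the cones. Then these are the maximal cones of a complete fan.
\end{lem}

\begin{proof}
Along a general path, the number of cones containing a point is the same before and after crossing a facet. This number is therefore one for a general point, so the cones cover $\R^n$ and have disjoint interiors. A general path near a point $v$ links any two cones containing $v$ by a chain of common facets containing $v$. Hence the smallest face containing $v$ is the same for all of these cones. Taking $v$ in the relative interior of the intersection of two cones, we see that this intersection is a face of each.
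\end{proof}

Both of our fans are invariant under the cyclic shift $e_1\mapsto e_2\mapsto e_3\mapsto e_1$. The index $i$ runs through $1,2,3$, is read modulo three, and is increased by one under the shift.

\subsection{A fourfold}\label{fourfold section}

In $\Z^4$, with the shift fixing $e_4$, consider the eleven primitive vectors
\[
\begin{array}{lll}
s=(0,0,0,-1), & a=(1,1,1,15), & \\
x_1=(3,1,0,4), & x_2=(0,3,1,4), & x_3=(1,0,3,4),\\
y_1=(3,16,5,64), & y_2=(5,3,16,64), & y_3=(16,5,3,64),\\
b_1=(-1,0,0,0), & b_2=(0,-1,0,0), & b_3=(0,0,-1,0),
\end{array}
\]
and the nine cones
\[
\begin{array}{ll}
\gamma=\<s,a,x_1,x_2,x_3,y_1,y_2,y_3\>, & \\
\sigma_i=\<s,x_i,y_i,x_{i+1},b_{i-1},b_i\>, & \tau=\<s,b_1,b_2,b_3\>,\\
\sigma_i'=\<a,y_{i-1},x_i,y_i,b_{i-1},b_i\>, & \tau'=\<a,b_1,b_2,b_3\>.
\end{array}
\]

\begin{lem}
These are the maximal cones of a complete fan $\Delta$.
\end{lem}

\begin{proof}
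Each row of the following table gives two cones, their common generators, and a linear function $u$ that vanishes on the common generators. It also gives the values of $u$ on the other generators of each cone, taken in the order in which the eleven vectors are listed above.
\[
\begin{array}{l|l|l|l}
\mbox{common facet} & u & u\geq 0 & u\leq 0\\ \hline
s,x_1,y_1,x_2 & (1,-3,9,0) & \gamma:\ 7,28,140,28 & \sigma_1:\ -1,-9\\
a,y_3,x_1,y_1 & (11,-5,99,-7) & \gamma:\ 7,56,280,1176 & \sigma_1':\ -11,-99\\
x_1,y_1,b_1,b_3 & (0,4,0,-1) & \sigma_1:\ 1,8 & \sigma_1':\ -11,-44\\
y_1,x_2,b_1 & (0,44,-128,-1) & \sigma_1:\ 1,40,128 & \sigma_2':\ -99,-1980,-44\\
s,x_2,b_1 & (0,1,-3,0) & \sigma_1:\ 1,1,3 & \sigma_2:\ -9,-45,-1\\
a,y_1,b_1 & (0,1,-16,1) & \sigma_1':\ 5,21,16 & \sigma_2':\ -9,-189,-1\\
s,b_1,b_3 & (0,1,0,0) & \sigma_1:\ 1,3,16 & \tau:\ -1\\
a,b_1,b_3 & (0,15,0,-1) & \sigma_1':\ 11,176,11 & \tau':\ -15\\
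b_1,b_2,b_3 & (0,0,0,1) & \tau':\ 15 & \tau:\ -1
\end{array}
\]
The rows and their shifts give six facets of each of $\gamma$, $\sigma_i$, and $\sigma_i'$, and four facets of each of $\tau$ and $\tau'$. In each cone, any two cyclically consecutive generators of a listed facet span its intersection with exactly one other listed facet. So the listed facets form a closed surface in a cross section of the boundary, and there are no other facets. Each cone is strongly convex, because the sum of its inward normals is positive on all of its generators. Finally, $(-1,-1,-1,-1)$ lies in $\tau$, and rows 1, 7, 8, and 9 show that it lies in no other cone. Now apply Lemma~\ref{fan}.
\end{proof}

The cone $\gamma$ is a cone over a combinatorial cube, with opposite vertices $s$ and $a$. The other six vertices form a hexagon, and the next proof follows the relations in the Chow group around this hexagon.

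\begin{prop}\label{chow}
The Chow group $A_2(X(\Delta))_\Q$ is zero.
\end{prop}

\begin{proof}
This group is spanned by the invariant surfaces \cite[Section~5.1]{Fulton}. By the table, they correspond to the twenty-seven cones spanned by the pairs
\[
x_iy_i,\quad x_{i+1}y_i,\quad sx_i,\quad x_{i+1}b_i,\quad ay_i,\quad y_ib_i,\quad sb_i,\quad ab_i,\quad b_ib_{i+1}.
\]
For such a pair $vw$, let $[vw]$ be the class of the surface divided by the index of $\Z v+\Z w$ in its saturation. If $u$ is an integral linear function with $u(v)=0$, then the divisor of $\chi^u$ on the invariant threefold corresponding to $v$ gives the relation
\[
\sum_w u(w)\,[vw]=0,
\]
where $w$ runs over the neighbors of $v$.

The neighbors of $x_2$ are $s$, $b_1$, $y_1$, and $y_2$, and the neighbors of $y_1$ are $a$, $b_1$, $x_1$, and $x_2$. Taking $u$ from rows 5 and 6, respectively, gives
\[
[x_2y_1]=45\,[x_2y_2]\quad\mbox{and}\quad 5\,[x_1y_1]=9\,[x_2y_1].
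\]
By symmetry, $[x_iy_i]=81\,[x_{i+1}y_{i+1}]$ for all $i$. Hence $[x_iy_i]=81^3[x_iy_i]$, and so $[x_iy_i]=[x_{i+1}y_i]=0$.

Suppose the neighbors $w$ of $v$ for which $[vw]$ is not yet known to vanish are linearly independent modulo $v$. Then the relations at $v$ show that all of the classes $[vw]$ vanish. Applying this at $x_{i+1}$ and $y_i$ gives $[sx_{i+1}]=[x_{i+1}b_i]=0$ and $[ay_i]=[y_ib_i]=0$. Applying it next at $s$ and $a$ gives $[sb_i]=[ab_i]=0$, and applying it at $b_i$ gives $[b_ib_{i+1}]=0$.
\end{proof}

\begin{thm}\label{fourfold}
Every vector bundle on $X(\Delta)$ is trivial.
\end{thm}

\begin{proof}
For $i=1,2,3$, the cone $\sigma_i$ contains $-e_i=b_i$ and $3e_i+e_{i+1}=x_i+4s$, where $i+1$ is read modulo three. The cone $\sigma_1$ also contains $-e_4=s$ and $4e_4+e_2=x_1+3b_1$. Since $\frac13+\frac13+\frac13+\frac14<\frac43$, Theorem~\ref{criterion} applies to $\Delta$. By Proposition~\ref{chow}, its hypothesis on $\ch_2$ holds for every vector bundle.
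\end{proof}

\subsection{Higher dimensions}

\begin{proof}[Proof of Theorem~\ref{main}]
We argue by induction on $n$, starting from Theorem~\ref{fourfold}. Let $\Sigma$ be a complete fan in $\R^n$ such that every vector bundle on $X(\Sigma)$ is trivial. Choose a lattice point $w$ in the interior of a maximal cone $\sigma$, and set $w_+=(0,1)$ and $w_-=(w,-1)$ in $\Z^n\oplus\Z$. The cones $\<\sigma',w_\pm\>$, for $\sigma'$ maximal in $\Sigma$, define a complete toric variety $X'$. The last coordinate gives a locally trivial fibration $f:X'\to\P^1$ with fiber $X(\Sigma)$, and the invariant curve $C$ corresponding to $\sigma$ is a section.

Since $w_++w_-=w$ is interior to $\sigma$, the union of $\<\sigma,w_+\>$ and $\<\sigma,w_-\>$ is a strongly convex cone, whose facets are the cones $\<\sigma'',w_\pm\>$ for the facets $\sigma''$ of $\sigma$. Replacing these two cones by their union gives a complete fan, by Lemma~\ref{fan}, and a birational toric morphism $\pi:X'\to X''$ that contracts $C$.

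Let $\E$ be a vector bundle on $X''$. Then $\pi^*\E$ is trivial on every closed fiber of $f$, so $\pi^*\E\cong f^*\F$ for a bundle $\F$ on $\P^1$, by cohomology and base change. Restricting to $C$ shows that $\F$ is trivial. Hence $\E=\pi_*\pi^*\E$ is trivial.
\end{proof}

\subsection{A threefold}

Eikelberg found a fan with no nontrivial piecewise-linear functions that has the combinatorial type of a triangular prism \cite{Eikelberg}. We use a hexagonal prism to exclude piecewise-quadratic functions as well. The fact that classes in $A^2$ of a toric threefold need not come from piecewise-quadratic functions was discovered by Katz and Payne \cite{KP}.

\begin{proof}[Proof of Theorem~\ref{equivariant}]
Consider the twelve shifts in $\Z^3$ of
\[
t_1=(3,1,0),\quad t_1'=(4,1,0),\quad b_1=(-1,0,0),\quad b_1'=(-2,-2,1).
\]
Let $\sigma_+$ be spanned by all of the $t_i$ and $t_i'$, let $\sigma_-$ be spanned by all of the $b_i$ and $b_i'$, and let
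\[
\sigma_i=\<t_i,t_{i+1}',b_i,b_{i-1}'\>\quad\mbox{and}\quad\sigma_i'=\<t_{i+1}',t_{i+1},b_i',b_i\>.
\]
The following table is read as in Section~\ref{fourfold section}, with the generators in the order $t_1,t_2,t_3,t_1',t_2',t_3',b_1,b_2,b_3,b_1',b_2',b_3'$.
\[
\begin{array}{l|l|l|l}
\mbox{common facet} & u & u\geq 0 & u\leq 0\\ \hline
t_1,t_2' & (1,-3,12) & \sigma_+:\ 3,37,1,49 & \sigma_1:\ -1,-29\\
t_2,t_2' & (1,0,0) & \sigma_+:\ 3,1,4,1 & \sigma_1':\ -1,-2\\
b_1,b_3' & (0,2,1) & \sigma_1:\ 2,9 & \sigma_-:\ -2,-1,-3,-6\\
b_1,b_1' & (0,1,2) & \sigma_1':\ 5,6 & \sigma_-:\ -1,-2,-6,-3\\
t_2',b_1 & (0,1,-4) & \sigma_1:\ 1,9 & \sigma_1':\ -1,-6\\
t_2,b_1' & (5,-2,6) & \sigma_2:\ 29,2 & \sigma_1':\ -2,-5
\end{array}
\]
The point $(1,1,1)$ lies only in $\sigma_+$, so these eight cones define a complete fan $\Sigma$, by Lemma~\ref{fan}.

We claim that a function $\Psi$ given by a quadratic form on each cone of $\Sigma$ is a global quadratic form. We may assume that $\Psi$ vanishes on $\sigma_+$. Let $Q$ be the form giving $\Psi$ on $\sigma_-$. For each of the six remaining cones $\sigma$, let $Q_\sigma$ be the form giving $\Psi$ on $\sigma$, and let $u_\sigma^\pm$ be the function in the table, or its shift, that cuts out $\sigma\cap\sigma_\pm$. Then $u_\sigma^+$ divides $Q_\sigma$ and $u_\sigma^-$ divides $Q_\sigma-Q$, so $Q$ vanishes on the line $u_\sigma^+=u_\sigma^-=0$. These six lines are spanned by the shifts of $(27,1,-2)$ and $(0,2,-1)$. Modulo two, these vectors are the $e_i+e_j$ and the $e_i$, on which no nonzero quadratic form vanishes. Hence the six linear conditions on $Q$ have odd determinant, and $Q=0$.

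It follows that $Q_\sigma=c(\sigma)u_\sigma^+u_\sigma^-$ for constants $c(\sigma)$. Evaluating $\Psi$ at $t_{i+1}'+b_i$ and at $t_{i+1}+b_i'$ gives
\[
9\,c(\sigma_i)=6\,c(\sigma_i')\quad\mbox{and}\quad 10\,c(\sigma_i')=58\,c(\sigma_{i+1}).
\]
So $58\,c(\sigma_{i+1})=15\,c(\sigma_i)$ for all $i$, and all six constants vanish. This proves the claim.

The equivariant Chow cohomology of $X(\Sigma)$ is the ring of piecewise-polynomial functions, and global forms of positive degree map to zero in ordinary Chow cohomology \cite{PayneChow}. By the claim, $\ch_2(\E)=0$ for every toric vector bundle $\E$. Since $\sigma_i$ contains $-e_i$ and $3e_i+e_{i+1}$, Theorem~\ref{criterion} shows that $\E$ is trivial.
\end{proof}

\begin{remk}
By \cite{PS}, the threefold $X(\Sigma)$ has vector bundles with $c_3\neq 0$. The forgetful map $K^0_T\to K^0$ on Grothendieck groups of vector bundles is therefore not surjective for $X(\Sigma)$, and one cannot use it to deduce a failure of the resolution property from Theorem~\ref{equivariant}.
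\end{remk}

\section{A normal threefold with only trivial bundles}

In this section we work over $\C$. Schr\"oer constructed complete normal surfaces with trivial Picard group by modifying a ruled surface and contracting two disjoint curves of positive genus \cite{Schroeer}. We imitate this one dimension higher, by contracting two sections of a $\P^1$-bundle over a blown-up abelian surface onto curves.

\subsection{Pencils with independent base points}

Let $J$ be the Jacobian of a very general curve $\Theta$ of genus two. Its N\'eron--Severi group is generated by the class $\theta$ of $\Theta$, with $\theta^2=2$. Let $\alb:A_0(J)\to J$ be the summation map. Then
\[
\psi:\Pic^0(J)\to J,\qquad \psi(\L)=\alb(\Theta\cdot\L),
\]
is an isomorphism. Every $\L\in\Pic^0(J)$ is translation invariant, and translation does not change the sum of a cycle of degree zero, so replacing $\Theta$ by a translate does not change $\psi$. Since the translates of $\Theta$ generate $\Pic(J)$,
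\begin{equation}\label{psi}
\alb(\M\cdot\L)=l\,\psi(\L)\quad\mbox{for $\M$ of class $l\theta$ and $\L\in\Pic^0(J)$.}
\end{equation}

Fix $\Z$-linearly independent points $p_1,p_2\in J$. Fix also $k\geq 4$ so large that, for every $\M$ of class $k\theta$, any four distinct points impose independent conditions on $|\M|$, and $\M\otimes I_{\{p_1,p_2\}}$ is globally generated. Set $e=2k^2-2$.

\begin{lem}\label{pencil}
Let $\Lambda\subset J$ be a countable subgroup containing $p_1$ and $p_2$. Then there is a pencil of curves of class $k\theta$, all of whose members are integral, whose base scheme consists of $p_1$, $p_2$, and $e$ further distinct points that are $\Z$-linearly independent in $J/\Lambda$.
\end{lem}

\begin{proof}
Enlarging $\Lambda$, we may assume that $J/\Lambda$ is torsion-free. By (\ref{psi}), twisting a line bundle $\M$ of class $k\theta$ by $\L\in\Pic^0(J)$ adds $2k\psi(\L)$ to $\alb(\M\cdot\M)$. So we may choose $\M$ with $\alb(\M\cdot\M)\notin\Lambda$.

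The curves in $|\M|$ through $p_1$ and $p_2$ form a projective space of dimension $k^2-3$. A nonintegral member is a sum of curves of classes $l\theta$ and $(k-l)\theta$, with $0<l<k$, and such sums in $|\M|$ form a family of dimension at most $l^2+(k-l)^2\leq k^2-6$. By this count and Bertini's theorem, the pencils with only integral members and $2k^2$ distinct base points form a dense open subset $G$ of the Grassmannian. The base points other than $p_1$ and $p_2$ form an \'etale cover of $G$ of degree $e$. On a connected Galois cover $\widetilde G$ that splits it, they give morphisms $q_1,\ldots,q_e:\widetilde G\to J$.

The variety of pencils in $G$ with an ordered pair of distinct base points other than $p_1$ and $p_2$ is open in a Grassmann bundle over an open subset of $J\times J$. So it is irreducible and dominates $J\times J$. Hence the monodromy is doubly transitive, and $q_1-q_2$ is not constant. The vectors $(n_j)\in\Z^e$ for which $\sum n_jq_j$ is constant therefore span a subrepresentation of $\Q^e$ that does not contain $(1,-1,0,\ldots,0)$. By double transitivity, $\Q^e$ is the sum of a trivial representation and a nontrivial irreducible one, so these vectors are all multiples of $(1,\ldots,1)$.

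At a very general point of $\widetilde G$, none of the nonconstant sums $\sum n_jq_j$ takes a value in $\Lambda$. Neither does any nonzero multiple of $\sum q_j=\alb(\M\cdot\M)-p_1-p_2$.
\end{proof}

\subsection{The construction}

Applying Lemma~\ref{pencil} twice, we obtain pencils $P^+$ and $P^-$ through $p_1$ and $p_2$ whose $2e+2$ base points are $\Z$-linearly independent. The sums of the base points of the two pencils differ, so their members are not linearly equivalent. Choose $\L\in\Pic^0(J)$ such that $\psi(\L)$ and the base points together are $\Z$-linearly independent.

Let $\beta:S\to J$ be the blowup of all of the base points $p$, with exceptional curves $R_p$. Let $R^\pm$ be the sum of the $R_p$ over the $e$ points that belong only to $P^\pm$, and let $Z=R_{p_1}-R_{p_2}$. The pencils give morphisms $f^\pm:S\to\P^1$ with connected fibers of class
\[
F^\pm\equiv k\beta^*\theta-R_{p_1}-R_{p_2}-R^\pm .
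\]
A component of a fiber of $f^\pm$ is either the strict transform of a member of $P^\pm$ or a component of $R^\mp$. It follows that $Z$ has degree zero on every such component, and that no curve is contracted by both $f^+$ and $f^-$. In particular, $F=F^++F^-$ is ample. Choose a positive integer $c$ such that $cF+Z$ and $cF-Z$ are ample, and then a positive integer $m$ so large that
\begin{equation}\label{large}
m^2>2e\kappa,\qquad\mbox{where }\kappa=cm+1 .
\end{equation}
Define
\[
\D=\O(mZ+R^+-R^-)\otimes\beta^*\L\quad\mbox{and}\quad\delta=c_1(\D)\equiv mZ+F^--F^+ .
\]
Then $\D$ is $f^+$-ample, $\D^{-1}$ is $f^-$-ample, and
\[
F^2=2e,\qquad \delta\cdot F^\pm=\pm e,\qquad \delta^2=-2(m^2+e).
\]

Let $\varphi:Y\to S$ be the $\P^1$-bundle that is the union of the two line bundles $Y^\pm=\Spec_S\bigoplus_{l\geq0}\D^{\pm l}$, and let $S^\pm\subset Y^\pm$ be their zero sections. The normal bundle of $S^\pm$ is $\D^{\mp1}$. By relative ampleness \cite[Section~8.8]{EGA}, the morphism
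\[
Y^\pm\to X^\pm=\Spec_{\P^1}\bigoplus_{l\geq0}f^\pm_*\D^{\pm l}
\]
is a proper birational map onto a normal variety. It restricts to $f^\pm$ on $S^\pm$, and is an isomorphism elsewhere. Gluing $X^+$ and $X^-$ along $Y\smallsetminus(S^+\cup S^-)$ gives a normal integral scheme $X$ of finite type, with a proper birational morphism $\pi:Y\to X$. The diagonal of $X$ is the image of the diagonal of $Y$ under $\pi\times\pi$, so it is closed. Thus $X$ is a complete normal threefold.

\subsection{Vector bundles on the threefold}

Let $\E$ be a vector bundle on $X$, and let $\V=\pi^*(\E\oplus\E^\vee)$. The restriction of $\V$ to $S^\pm$ is pulled back from $\P^1$ by $f^\pm$.

\begin{lem}\label{c2}
The class $\ch_2(\V)=-c_2(\V)$ is numerically trivial.
\end{lem}

\begin{proof}
By the projective bundle formula, $c_2(\V)=S^+\cdot\varphi^*\alpha+\varphi^*z$ in the Chow ring of $Y$, for some $\alpha\in\Pic(S)$ and $z\in A_0(S)$. This class restricts to zero on $S^-$ and on $S^+$. The first restriction gives $z=0$, and the second then gives $\alpha\cdot\delta=0$ in $A_0(S)$.

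Write $\alpha=\beta^*\M+\sum n_pR_p$, with $\M$ of class $l\theta$, and $\delta=\beta^*\L+\sum d_pR_p$. Each $d_p$ is $\pm1$ or $\pm m$. By (\ref{psi}),
\[
0=\alb\beta_*(\alpha\cdot\delta)=l\,\psi(\L)-\sum n_pd_p\,p .
\]
By linear independence, $l$ and all of the $n_p$ are zero. Hence $\alpha\equiv0$.
\end{proof}

Let $E=S^++S^-$ and $H=\kappa\varphi^*F+E$. The restrictions of $H$ to the two sections are
\[
H|_{S^\pm}=\kappa F\mp\delta\equiv m(cF\mp Z)+2F^\pm,
\]
which are ample. So $\frac12H$ is the tautological class of a sum of two ample $\Q$-line bundles, and $H$ is ample.

\begin{lem}\label{semistable}
The bundle $\V$ is semistable for $(H,H)$.
\end{lem}

\begin{proof}
We have $E^2=(S^--S^+)^2=\varphi^*\delta^2$, and $E$ has degree two on the fibers of $\varphi$. For $x=\varphi^*\xi+tE$ and $x'=\varphi^*\xi'+t'E$, it follows that
\[
(x,x')=x\cdot x'\cdot H=2\,\xi\cdot\xi'+2\kappa\,(t\xi'+t'\xi)\cdot F-4(m^2+e)\,tt' .
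\]
Let $C^\pm\subset S^\pm$ be a general fiber of $f^\pm$, and let $C=C^++C^-$. Then
\[
x\cdot C=(\xi-t\delta)\cdot F^++(\xi+t\delta)\cdot F^-=\xi\cdot F-2et .
\]
Set $B=(m^2+e-e\kappa)\,\varphi^*F+e(\kappa+1)\,E$. Substituting in these formulas gives
\[
(B,x)=2(m^2+e+e\kappa^2)\,(x\cdot C)
\]
for every divisor class $x$. Now $H\cdot C=2e(\kappa-1)$ is positive, and $B\cdot C=2e(m^2-2e\kappa)$ is positive by (\ref{large}). Hence $(B,H)>0$ and $(B,B)>0$.

Let $\F\subset\V$ be a saturated subsheaf of rank $r$. The map $\det\F\to\bigwedge^r\V$ does not vanish along the divisor $S^\pm$, so it is nonzero on a general fiber $C^\pm$. Since $\V$ is trivial on $C^\pm$, we get $c_1(\F)\cdot C^\pm\leq0$. Therefore $(B,c_1(\F))\leq0$, and Proposition~\ref{test} applies.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{normal}]
By Lemmas~\ref{c2} and \ref{semistable} and Theorem~\ref{flat}, $\V$ is an iterated extension of unitary flat bundles. Since $\pi_1(Y)=\pi_1(J)$ is free abelian, $\V$ has a filtration by subbundles $\V_i$ whose quotients are line bundles in $\Pic^0(Y)$.

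The curve $C^+$ maps isomorphically onto a smooth ample curve in $J$. By the Lefschetz hyperplane theorem, the restriction maps
\[
\Pic^0(Y)\to\Pic^0(C^+)\quad\mbox{and}\quad H^1(Y,\O)\to H^1(C^+,\O)
\]
are injective. Each $\V_i|_{C^+}$ is a degree zero subbundle of a trivial bundle, so it is a constant subbundle. Hence the line bundles $\V_i/\V_{i-1}$ are trivial on $C^+$, and therefore on $Y$. If $\V_{i-1}$ is trivial, then the extension $0\to\V_{i-1}\to\V_i\to\O\to0$ splits on $Y$, because it splits on $C^+$. By induction $\V$ is trivial, and so $\E$ is trivial by Remark~\ref{double}.
\end{proof}

\end{document}
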